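\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Universality and sharp thresholds for\\ bootstrap percolation with recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In bootstrap percolation an infected site never recovers. In this paper, two central theorems of the subject are extended to processes without this property. First, every order-preserving two-state cellular automaton on $\Z^d$ is shown to belong to one of $d+1$ universality classes, which can be read off from its action on half-spaces. The class determines whether every positive initial density leads to total infection and, if so, the critical probability on a torus up to a constant in the exponent. Second, a sharp threshold with an explicit constant is given, for all $2\le r\le d$ and $0\le s\le r$, for the process on $[n]^d$ in which a site needs $r$ infected neighbours to become infected and $s$ to remain so. This includes the process of Coker and Gunderson and the biased majority rule in all dimensions.
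\end{abstract}

\section{Introduction}\label{S:intro}

Consider a cellular automaton $F$ whose sites are either `healthy' or `infected'. Let the initial set $X_0$ of infected sites contain each site independently with probability $p$, and set $X_{t+1}=F(X_t)$. The basic question is how large $p$ must be for the infection to take over. On a finite graph $\Gamma$, the set $X_0$ \emph{percolates} if some $X_t$ is the whole vertex set, and the \emph{critical probabilities} are
\[
p_c(\Gamma,F)=\inf\{p \mid \prob_p(X_0\text{ percolates})\ge 1/2\},\qquad
p_c(\Z^d,F)=\inf\{p\mid \prob_p(0\in X_t)\to1\}.
\]

For bootstrap percolation, introduced in \cite{CLR}, there are two definitive answers. The first concerns the $r$-neighbour rule. Following \cite{AL,Sch92,CC,CM}, Holroyd \cite{Hol} found the sharp threshold in two dimensions, and Balogh, Bollob\'as, Duminil-Copin and Morris \cite{BBM,BBDM} proved that for all $2\le r\le d$ the critical probability on $[n]^d$ is
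\begin{equation}\label{E:BBDM}
\big((\lambda(d,r)+o(1))/\log_{(r-1)}n\big)^{d-r+1},
\end{equation}
where $\log_{(k)}$ is the $k$-times iterated logarithm. The second is the universality theorem of Balister, Bollob\'as, Morris and Smith \cite{BBMS1,BBMS2,BBMS3}, preceded in two dimensions by \cite{BSU,BDMS}, which classifies all bootstrap rules.

Much less is known when sites can recover. Schonmann \cite{Sch90} found the order of the critical probability for the biased majority rule in two dimensions. Coker and Gunderson \cite{CG} proved a sharp threshold for the two-dimensional $2$-neighbour rule in which isolated infected sites recover, and asked about other dimensions. Zehmakan \cite{Zeh} found the order of the critical probability for `two-way' $r$-neighbour bootstrap percolation in all dimensions, and asked whether the threshold is sharp. No classification of general rules with recovery seems to be known. Both answers are extended here, beginning with the classification.

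\begin{definition}
Let $\U$ be a non-empty finite family of non-empty finite subsets of $\Z^d$. The map
\[
F(X)=\{x\mid x+U\subseteq X\text{ for some }U\in\U\}
\]
is called an \emph{attractive automaton}. It is a \emph{bootstrap rule} if $X\subseteq F(X)$ for all $X$. For unit vectors $u$ and for $v\in\mathbb R^d$, set
\begin{gather*}
w(u)=\max_{U\in\U}\min_{y\in U}\ip{-y}{u},\qquad S_v=\{u\mid w(u)\le\ip vu\},\\
W=\{v\mid \ip vu\le w(u)\text{ for all }u\}.
\end{gather*}
\end{definition}

The attractive automata are exactly the non-constant order-preserving two-state cellular automata. The number $w(u)$ is a speed, which may be negative: $F$ maps the half-space $\{\ip xu<a\}$ to $\{\ip xu<a+w(u)\}$. The set $W$ is the Wulff shape familiar from growth models \cite{Wil,GG}.

For a bootstrap rule, $S_0$ is the \emph{stable set}. Its \emph{resistance}, defined in \cite[Section 2]{BBMS3}, is an integer in $[1,d+1]$ that depends only on this set. The resistance is $1$ exactly when the stable set misses an open hemisphere, and is $d+1$ exactly when every hemisphere contains a non-empty open subset of the stable set.

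For a general attractive automaton, define $r(F)=d+1$ if $W=\emptyset$. Otherwise let $r(F)$ be the resistance of $S_v$, where $v$ is a rational point of $W$. It is checked in Section \ref{S:univ} that this is well defined.

\begin{theorem}\label{T:univ}
Let $d\ge2$, let $F$ be an attractive automaton on $\Z^d$ and let $r=r(F)$.
\begin{enumerate}[(a)]
\item If $r=1$, then $p_c(\Z_n^d,F)=n^{-\Theta(1)}$.
\item If $2\le r\le d$, then $p_c(\Z_n^d,F)=(\log_{(r-1)}n)^{-\Theta(1)}$.
\item $p_c(\Z^d,F)>0$ if and only if $r=d+1$.
\end{enumerate}
\end{theorem}

For bootstrap rules, Theorem \ref{T:univ} is the theorem of \cite{BBMS1,BBMS2,BBMS3}, and that case is used in the proof. One cannot simply forbid recovery, since this can change the class: the shift $X\mapsto X+e_1$ preserves density, while $X\mapsto X\cup(X+e_1)$ has resistance $1$. Instead, $F$ is trapped between two bootstrap rules with the same stable set, in a moving frame.

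The condition in (c) is a first-order statement over the reals. It is therefore decidable whether an attractive automaton reaches total infection from every positive density. By contrast, Salo, Theyssier and T\"orm\"a \cite{STT} showed that the question is undecidable if one forbids recovery and drops order preservation.

\begin{definition}
For $0\le s\le r$, let $\R_{r,s}$ be the following rule. A healthy site becomes infected if it has at least $r$ infected neighbours, and an infected site remains infected if and only if it has at least $s$ infected neighbours.
\end{definition}

These are the order-preserving rules that see only the state of a site and its number of infected neighbours. The cases $r=1$ and $r>d$ are elementary. The rule $\R_{r,0}$ is bootstrap percolation, $\R_{2,1}$ is the rule of \cite{CG}, $\R_{r,r}$ is two-way bootstrap percolation and $\R_{d,d}$ is the biased majority rule. Set
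\[
N=2^{\min\{s,r-1\}},\qquad \lambda=\lambda(d,r,s)=\int_0^\infty-\log\beta(z^{d-r+1})\,dz,
\]
where $\beta$ is the positive root of the explicit cubic equation \eqref{E:beta} below.

\begin{theorem}\label{T:sharp}
Let $2\le r\le d$, $0\le s\le r$ and $0<\eps<\lambda$. For the rule $\R_{r,s}$ on either $[n]^d$ or $\Z_n^d$,
\[
\prob_p(X_0\text{ percolates})=
\begin{cases}
1-o(1)&\text{if }p^N\ge\big((\lambda+\eps)/\log_{(r-1)}n\big)^{d-r+1},\\
o(1)&\text{if }p^N\le\big((\lambda-\eps)/\log_{(r-1)}n\big)^{d-r+1}.
\end{cases}
\]
\end{theorem}

\begin{corollary}\label{C:pc}
For the same parameters,
\[
p_c([n]^d,\R_{r,s})=\left(\frac{\lambda+o(1)}{\log_{(r-1)}n}\right)^{(d-r+1)/N}.
\]
In particular, the biased majority rule on $[n]^2$ has $p_c=(\pi/6+o(1))/\sqrt{\log n}$.
\end{corollary}

The case $s=0$ is \eqref{E:BBDM}, and the case $(d,r,s)=(2,2,1)$ is the main theorem of \cite{CG}. The other cases appear to be new.

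The proof of Theorem \ref{T:sharp} draws on several earlier ideas. Tiles are taken from \cite{CG}, merging from \cite{AL}, hierarchies from \cite{Hol}, growth by faces from \cite{Sch92,BBM}, slicing from \cite{CC}, and blocks of bounded width with gaps along their edges from \cite{BBDM}. The new points are the description of all smallest surviving sets, the convexity of the resulting cost function, and a crossing estimate that holds for dependent initial data and unbounded thickness. The last of these allows slices so thick that they are rarely crossed, which removes the path counting of \cite{CC,BBDM}.

Notation and tools are collected in Sections \ref{ss:not} and \ref{ss:tools}. Theorem \ref{T:univ} is proved in Section \ref{S:univ}. Tiles and the function $\beta$ are studied in Section \ref{S:tiles}, and the two halves of Theorem \ref{T:sharp} are proved in Sections \ref{S:lb} and \ref{S:ub}.

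\subsection{Notation}\label{ss:not}

Neighbours are nearest neighbours, while distances and diameters are taken in the $\ell_\infty$ norm. A site $x$ is even or odd according to its coordinate sum $|x|$. A \emph{box} is a product of finite intervals of integers, and its side lengths are the numbers of points in these intervals. A \emph{unit $k$-cube} is a box with $k$ sides of length $2$ and all others of length $1$. The \emph{bounding box} of a finite set is the smallest box containing it.

From Section \ref{S:tiles} onwards, $d,r,s$ are fixed, $\R=\R_{r,s}$, $p$ is sufficiently small, and
\[
D=d-r+2,\qquad q=p^N,\qquad K=q^{-1/(D-1)}.
\]
Asymptotic notation then refers to $p\to0$. The letters $c$ and $C$ denote positive constants that do not depend on $p$.

\subsection{Probabilistic tools}\label{ss:tools}

Harris's lemma \cite{Har} states that increasing events are positively correlated, as are decreasing events. The van den Berg--Kesten inequality \cite{BK} states that two increasing events occur disjointly with probability at most the product of their probabilities. If $U_1,\dots,U_m$ are sets of $N$ sites, then Harris's lemma and Janson's inequality \cite{Jan} give
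\begin{equation}\label{E:Janson}
(1-p^N)^m\le\prob(U_i\not\subseteq X_0\text{ for all }i)\le\exp(-mp^N+\Delta),
\end{equation}
where $\Delta$ is the sum of $p^{|U_i\cup U_j|}$ over intersecting pairs with $i\ne j$.

\begin{lemma}\label{L:couple}
Let $(U_i)$ be sets of at most $a$ sites, with each site in at most $b$ of them. Then $\{i\mid U_i\subseteq X_0\}$ stochastically dominates a product measure of density $(p/b)^a$.
\end{lemma}

\begin{proof}
Mark each pair $(i,x)$ with $x\in U_i$ independently with probability $p/b$. The sites that belong to a marked pair are selected independently, each with probability at most $p$. They include all of $U_i$ whenever all pairs $(i,x)$ are marked, and these events are independent for different $i$.
\end{proof}

\section{Infection with self-sustaining sets}\label{S:univ}

Call $Z\subseteq\bigcup\U$ a \emph{blocker} if it meets every member of $\U$. A blocker can be formed by choosing from each $U\in\U$ a point that minimises $\ip{-y}{u}$, so
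\[
w(u)=\min_Z\max_{z\in Z}\ip{-z}u.
\]
By the separation theorem,
\begin{equation}\label{E:W}
W=\bigcap_{Z\text{ a blocker}}\operatorname{conv}(-Z).
\end{equation}
Thus $W$ is a rational polytope, and has a rational point if it is non-empty. If $v\neq v'$ both lie in $W$, then $S_v$ misses the open hemisphere $\{\ip{v'-v}u>0\}$. So $r(F)=1$ for every choice of $v$ unless $W$ has at most one point.

The intersection \eqref{E:W} is the one in Toom's criterion for erosion \cite{Toom}, and the following lemma is a form of his construction of sets that are not eroded.

\begin{lemma}\label{L:M}
If $0\in W$, there is a finite non-empty set $M$ with $M\subseteq F(M)$.
\end{lemma}

\begin{proof}
By \eqref{E:W}, for each blocker $Z$ there is a non-empty finite sequence of elements of $Z$ with sum $0$. Let $C_Z$ be its set of partial sums. For each $x\in C_Z$ there is a $z\in Z$ with $x+z\in C_Z$. The Minkowski sum $M=\sum_ZC_Z$ has this property for all blockers $Z$ at once. Hence for $x\in M$ the set $\{y\in\bigcup\U\mid x+y\notin M\}$ is not a blocker, which means that $x+U\subseteq M$ for some $U\in\U$.
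\end{proof}

\begin{proposition}\label{P:sandwich}
For each $v\in\mathbb Q^d$ there is a bootstrap rule $G^+$ with stable set $S_v$ and $p_c(\Gamma,G^+)\le p_c(\Gamma,F)$, where $\Gamma$ is $\Z^d$ or any torus $\Z_n^d$. If $v\in W$, there are also a bootstrap rule $G^-$ with stable set $S_v$ and an integer $a\ge1$, independent of $\Gamma$, with
\[
p_c(\Gamma,F)\le a\,p_c(\Gamma,G^-)^{1/a}.
\]
\end{proposition}

\begin{proof}
Choose $T\ge1$ with $Tv\in\Z^d$ and set $G(X)=F^T(X)-Tv$. This is an attractive automaton with speeds $w_G(u)=T(w(u)-\ip vu)$. The set $G^k(X_0)$ is a translate of $X_{Tk}$. Since the fully infected state is fixed, and $\prob(0\notin X_{t+1})\le|U|\,\prob(0\notin X_t)$ for any $U\in\U$, the automata $F$ and $G$ have the same critical probabilities.

Set $G^+(X)=X\cup G(X)$. This is a bootstrap rule that dominates $G$, and its stable set is $\{w_G\le0\}=S_v$.

If $v\in W$, then $w_G\ge0$, so Lemma \ref{L:M} gives a finite non-empty set $M\subseteq G(M)$. Define
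\[
G^-(Y)=\{x\mid x+M\subseteq G(Y+M)\}.
\]
This is an attractive automaton. It is a bootstrap rule, since $Y+M\subseteq G(Y+M)$. If $Y=\{\ip xu<0\}$ and $b=\max_{y\in M}\ip yu$, then
\[
Y+M=\{\ip xu<b\},\quad G(Y+M)=\{\ip xu<b+w_G(u)\},\quad G^-(Y)=\{\ip xu<w_G(u)\}.
\]
So the stable set of $G^-$ is again $S_v$.

Now take $Y=\{x\mid x+M\subseteq X_0\}$. By induction on $k$,
\[
(G^-)^k(Y)+M\subseteq G^k(Y+M)\subseteq G^k(X_0).
\]
This also holds on a torus, by periodic extension. By Lemma \ref{L:couple}, the set $Y$ dominates a product measure of density $(p/a)^a$ with $a=|M|$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:univ}]
If $W\ne\emptyset$, then $G^+$ and $G^-$ both have resistance $r(F)$. The result follows from Proposition \ref{P:sandwich} and the theorem for bootstrap rules.

Suppose that $W=\emptyset$. The function $f(v)=\max_u(\ip vu-w(u))$ is continuous and positive and tends to infinity, so it has a minimum, at $v_0$ say. The directions $u$ that attain $f(v_0)$ meet every closed hemisphere. Otherwise they would all satisfy $\ip ue>0$ for some $e$, and by compactness a small move from $v_0$ in the direction $-e$ would decrease $f$.

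Take a rational $v$ with $\|v-v_0\|_2<f(v_0)$. The open set $\{u\mid w(u)<\ip vu\}\subseteq S_v$ contains all of these directions, so it meets every hemisphere in a non-empty open set. Thus $G^+$ has resistance $d+1$, and $p_c(\Z^d,F)\ge p_c(\Z^d,G^+)>0$.
\end{proof}

\section{Infection with tiles}\label{S:tiles}

When $s=r$, the next state of a site does not depend on its own state, so the even sites of $X_0$ evolve independently of the odd ones. Let $\Omega$ be the set of even sites if $s=r$, and let $\Omega=\Z^d$ otherwise.

\begin{definition}
A \emph{half} of a unit cube is the set of its even sites or the set of its odd sites. A \emph{tile} is a subset of $\Omega$ that is
\begin{itemize}
\item a unit $s$-cube, allowed when $s\le r-1$, or
\item a half of a unit $r$-cube, allowed when $s\ge r-1$.
\end{itemize}
The \emph{cube} of a tile is its bounding box. A tile is \emph{infected} if it is contained in $X_0$.
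\end{definition}

Every tile has $N$ sites. An infected $s$-cube stays infected, and an infected half infects the other half at the next step. No other set of at most $N$ sites survives. For $s=r$, the fact that smaller sets die is due to Zehmakan \cite{Zeh}.

\begin{lemma}\label{L:die}
If $A\subseteq\Omega$ has at most $N$ sites and is not a tile, then $\R^N(A)=\emptyset$.
\end{lemma}

\begin{proof}
Recall that $v\geq1$ points of a lattice $\Z^k$ span at most $\frac v2\log_2v$ edges, with equality only for unit cubes. Indeed, split the points by a coordinate hyperplane into parts of sizes $1\le v_1\le v_2$. These are joined by at most $v_1$ edges, and $v_1\log_2v_1+v_2\log_2v_2+2v_1\le v\log_2v$, with equality only if $v_1=v_2$. Both claims follow by induction.

Let $m=r-s$ and consider the graph $\Z^d\times\{0,1\}^m$. If $m=0$, use $\Z^d\times\{0,1\}$ instead, with the edges in the last direction deleted. For $A\subseteq\Z^d$, let $A^0$ and $A^1$ be the sets of even and of odd vertices above $A$. Each has $2^{r-1}|A|/N$ elements. An odd vertex above $x$ has one neighbour in $A^0$ for each neighbour of $x$ in $A$, and $m$ more if $x\in A$. Hence every vertex of $\R(A)^1$ has at least $r$ neighbours in $A^0$.

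Suppose that $1\le|A|\le N$ and $|\R(A)|\ge|A|$, and choose $B\subseteq\R(A)$ with $|B|=|A|$. Then $A^0\cup B^1$ has $v=2^r|A|/N\le2^r$ vertices and spans at least $rv/2$ edges. So $|A|=N$ and $A^0\cup B^1$ is a unit $r$-cube, all of whose edges are present.

If $m=0$, this cube does not use the extra direction, and $A$ is a half of an $r$-cube. If $m=1$, then $A$ is either such a half or an $(r-1)$-cube. If $m\ge2$, the cube uses all the extra directions, since it contains all even vertices above a site of $A$. In that case $A$ is an $s$-cube.

Thus the set in the statement loses at least one site at the first step, and at each later step until it is empty.
\end{proof}

A \emph{$j$-face} is a box $\Phi$ together with vectors $v_1,\dots,v_j\in\{\pm e_1,\dots,\pm e_d\}$, lying along distinct axes in which $\Phi$ has side length $1$. One should think of the boxes $\Phi-v_i$ as already infected. A tile \emph{touches} an $(r-1)$-face if its cube meets $\Phi$ or one of the boxes $\Phi+v_i$. Since one can choose $c|\Phi|$ disjoint tiles whose cubes meet $\Phi$,
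\begin{equation}\label{E:touch}
\prob(\Phi\text{ is touched by an infected tile})\ge1-e^{-cq|\Phi|}.
\end{equation}

Growth through the consecutive $(r-1)$-faces $\Phi_u=\Phi+uv_1$, $u\in\Z$, needs a precise count. Choose coordinates so that $v_1=e_1$, the other $v_i$ are the last $r-2$ basis vectors, and the last $r-2$ coordinates vanish on $\Phi$.

Consider unit cubes with sides of length $2$ in the directions $J\subseteq[d]$. Let $\nu(J)$ be the number of tiles with a given such cube. It equals $1$ if $|J|=s$, equals $2$ if $|J|=r=s+1$, and equals $0$ otherwise. Let $\chi(J)=1$ if $1\in J$ and $\chi(J)=0$ otherwise, and let $t(J)=|J\cap[D+1,d]|$.

In the last $r-2$ coordinates, such a cube has $2^t$ positions that contain the origin. In these positions it can touch $2+\chi$ consecutive faces. It has $2^t(r-2-t/2)$ positions that contain a basis vector but not the origin, and in these it can touch $1+\chi$ consecutive faces. For $k=1,2,3$, set
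\[
a_k=\sum_{J\subseteq[d]}\nu(J)\,2^{t(J)}\Big(\mathbf 1_{\{k=2+\chi(J)\}}+\big(r-2-\tfrac{t(J)}2\big)\mathbf 1_{\{k=1+\chi(J)\}}\Big),\qquad c_k=a_k+\dots+a_3.
\]
If the sides of $\Phi$ are $O(K)$, then for each interval $I$ of $k$ integers,
\begin{equation}\label{E:count}
\#\{\text{tiles touching exactly the faces }\Phi_u,\ u\in I\}=a_k|\Phi|+O(K^{D-2}).
\end{equation}

\begin{definition}
For $y>0$, let $\beta=\beta(y)$ be the positive solution of
\begin{equation}\label{E:beta}
\frac{1-e^{-c_1y}}{\beta}+\frac{e^{-c_1y}(1-e^{-c_2y})}{\beta^2}+\frac{e^{-(c_1+c_2)y}(1-e^{-c_3y})}{\beta^3}=1,
\end{equation}
and set $g(y)=-\log\beta(y)$, so that $\lambda=\int_0^\infty g(z^{D-1})\,dz$.
\end{definition}

The solution is unique and smooth in $y$, and $1-e^{-c_1y}\le\beta<1$. Hence $0<\lambda<\infty$.

For $(d,r,s)=(2,2,1)$ one finds $(c_1,c_2,c_3)=(4,4,3)$, which gives the cubic of \cite{CG}. For $d=r=s=2$ one finds $(1,1,1)$, so $\beta^3-\beta^4=x^3-x^4$ with $x=e^{-y}$. Holroyd, Liggett and Romik \cite{HLR} showed that the decreasing solution of $f^a-f^b=x^a-x^b$ satisfies $\int_0^1-\log f(x)\,dx/x=\pi^2/(3ab)$. So $\lambda(2,2,2)=\pi^2/36$, as claimed in Corollary \ref{C:pc}.

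\begin{lemma}\label{L:cross}
Fix $k$, let $\Phi$ be an $(r-1)$-face with sides $O(K)$, and set $y=q|\Phi|$. The probability that each of $\Phi_1,\dots,\Phi_k$ is touched by an infected tile is $H_k(y)+o(1)$, uniformly in $\Phi$, where
\[
\beta(y)^{k+2}\le H_k(y)\le\beta(y)^k.
\]
The same holds if only tiles within the range of $\Phi$ in the coordinates $2,\dots,D$ are used.
\end{lemma}

\begin{proof}
Select each interval of $i\le3$ integers independently with probability $1-e^{-a_iy}$, and let $H_k$ be the probability that $1,\dots,k$ are all covered. For $I\subseteq[k]$, apply \eqref{E:Janson} to the tiles that touch some $\Phi_u$ with $u\in I$. There are $O(1/q)$ of them, and $\Delta=O(p^{N+1}/q)=o(1)$. By \eqref{E:count}, the probability that none is infected differs by $o(1)$ from the probability that no point of $I$ is covered. The first claim follows by inclusion--exclusion. The restriction in the last sentence of the lemma only alters the error term in \eqref{E:count}.

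Classify by the last starting point of a selected interval that covers $k$. For $k\ge1$, this gives
\[
H_k=(1-e^{-c_1y})H_{k-1}+e^{-c_1y}(1-e^{-c_2y})H_{k-2}+e^{-(c_1+c_2)y}(1-e^{-c_3y})H_{k-3},
\]
with $H_0=H_{-1}=H_{-2}=1$. The bounds follow from \eqref{E:beta} by induction.
\end{proof}

\begin{lemma}\label{L:convex}
The function $g$ is strictly decreasing and convex.
\end{lemma}

\begin{proof}
For $k=1,2,3$, set
\[
w_k=e^{-(c_1+\dots+c_{k-1})y}\beta^{-k},\qquad\pi_k=(1-e^{-c_ky})w_k,\qquad\tau_k=\pi_k+\dots+\pi_3.
\]
Then \eqref{E:beta} says that $\tau_1=1$. Since $w_k-\pi_k=\beta w_{k+1}$, induction gives
\[
\delta_k:=w_k-\tau_k=(1-\beta)(w_1+\dots+w_k).
\]
Let $G=-g'$, $x_k=c_k+G$, $z_k=x_1+\dots+x_k$, $z_0=0$ and $\kappa=\sum\tau_k=\sum k\pi_k$. One has
\[
w_k'=-(z_k-c_k)w_k,\qquad \pi_k'=c_kw_k-z_k\pi_k.
\]
The identity $\sum\pi_k'=0$ says that the numbers $f_k=c_kw_k-\tau_kx_k=c_k\delta_k-\tau_kG$ have sum $0$. So $\kappa G=\sum c_k\delta_k>0$, and $g$ is strictly decreasing.

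Next it is shown that $f_1\le G/8$. Since $1+\beta e^{c_1y}\ge e^{c_1y}$, for $k=2$ and then for $k=3$ one has $(w_1+\dots+w_k)/w_k\ge e^{c_1y}$. Using $1-e^{-x}\le x\le e^x-1$, for these $k$,
\[
c_k\delta_k\ge\frac{\pi_k\delta_k}{yw_k}\ge\pi_k\frac{(1-\beta)e^{c_1y}}{y}\ge\pi_k\frac{(1-\beta)c_1}{1-e^{-c_1y}}=\pi_k\frac{c_1\delta_1}{\pi_1}.
\]
Summing over $k$ gives $c_1\delta_1\le\pi_1\kappa G\le\pi_1(3-2\pi_1)G\le9G/8$, as required.

Finally, the identity $\sum\pi_k''=0$ and summation by parts give
\begin{align*}
\kappa g''&=\sum c_kw_k(2z_k-c_k)-\sum\pi_kz_k^2=\sum f_k(z_k+z_{k-1})+G\sum\tau_kx_k\\
&=-f_1(x_1+x_2)+f_3(x_2+x_3)+G(x_1+\tau_2x_2+\tau_3x_3).
\end{align*}
Since $f_1\le G/8$, $f_3\ge-\tau_3G$, $\tau_2\ge\tau_3$ and $x_1\ge x_2$, this is non-negative.
\end{proof}

\section{Lower bound for probability of percolation}\label{S:lb}

\subsection{Filling faces}

For $s<r$, call a site $x$ \emph{secure} if $x\in X_t$ for all large $t$. For $s=r$, require this only for $t\equiv|x|\pmod2$. Call the cube of a tile \emph{firm}, unless $s=r-1$ and the tile is a half. A site $x$ is secure in each of the following cases.
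\begin{enumerate}[(S1)]
\item It lies in the firm cube of an infected tile.
\item It has $r$ secure neighbours.
\item It has $r-1$ secure neighbours, and either $x$ or a further neighbour lies in the cube of an infected tile.
\end{enumerate}
Only (S3) for a cube that is not firm needs comment. The sites of such a cube are infected at arbitrarily late times, so the same is true of $x$. The site $x$ then stays infected, since it has $r-1=s$ secure neighbours.

A $j$-face $\Phi$ is \emph{fillable} if, once the boxes $\Phi-v_i$ are declared secure, repeated application of (S1)--(S3) to sites of $\Phi$ makes all of $\Phi$ secure. This is an increasing event, determined by the sites within distance $2$ of $\Phi$. An $(r-1)$-face touched by an infected tile is fillable, by one application of (S3) followed by (S2).

A $j$-face can be built up by adding one layer at a time to a box inside it. A layer added in direction $v$ is a $(j+1)$-face with $v_{j+1}=v$, and it becomes secure if it is fillable. Say that a $j$-face has \emph{size $L$} if its other $d-j$ side lengths lie in $\{L,L+1\}$. Let $\sigma_j$ be the infimum, over all $L\ge1$ and all $j$-faces of size $L$, of the probability of being fillable.

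\begin{lemma}\label{L:nucl}
For every $\eps>0$ and small $p$, $\ \sigma_{r-2}\ge\exp(-(D\lambda+\eps)K)$.
\end{lemma}

\begin{proof}
Fix $z>0$ small and $B,k$ large. A corner site of the face satisfies (S1) with probability at least $q$. Starting from this site, extend the $D$ sides in turn. While the current side length $L$ lies in $[zK,BK]$ and there is room, add $k$ layers in each direction at a time. Otherwise add one layer in each direction. It suffices that every added layer is touched by an infected tile. By Harris's lemma, the probability of this is at least the product over the steps.

By \eqref{E:touch}, the single layers contribute to minus the logarithm of the product at most
\[
DK\int_{(0,z)\cup(B-1,\infty)}-\log\big(1-e^{-cx^{D-1}}\big)\,dx+O(1).
\]
This is at most $\eps K/3$ for suitable $z$ and $B$. By Lemma \ref{L:cross}, a group of $k$ layers added at side length $L$ contributes at most $(k+2)g((L/K)^{D-1})+o(1)$. As $g$ is decreasing, the groups contribute at most $(1+2/k)D\lambda K+o(K)$ in total. Now take $k$ large.
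\end{proof}

\subsection{Filling the grid}

Fix $\eps>0$ and set
\[
L_{r-1}=K^3,\qquad L_{r-2}=e^{(\lambda+\eps)K},\qquad L_j=\exp\big(L_{j+1}(\log L_{j+1})^2\big)\quad(0\le j\le r-3).
\]
Then $\log_{(r-1)}L_0=(\lambda+\eps+o(1))K$.

\begin{lemma}\label{L:fill}
There is a $\gamma>0$ such that, for small $p$ and $0\le j\le r-1$, every $j$-face of size $L\ge L_j$ is fillable with probability at least $1-\exp(-L^\gamma)$. Moreover, $\sigma_j\ge1/L_j$ for $j\le r-3$.
\end{lemma}

\begin{proof}
The proof is by downward induction on $j$, with $\gamma$ decreased at each step. The case $j=r-1$ follows from \eqref{E:touch}.

For $j\le r-3$, build a $j$-face from a corner site. There are at most $d(L_{j+1}+1)$ layers of size less than $L_{j+1}$. Each is fillable with probability at least $\sigma_{j+1}\ge L_{j+1}^{-D}$, by Lemma \ref{L:nucl} or by induction. The larger layers are all fillable with probability at least $1/2$. By Harris's lemma,
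\[
\sigma_j\ge\tfrac q2\,L_{j+1}^{-Dd(L_{j+1}+1)}\ge1/L_j.
\]
Together with Lemma \ref{L:nucl}, this shows that there is a constant $0<\alpha<1$ such that $\sigma_j\ge L^{-(d-j)+\alpha}$ whenever $j\le r-2$ and $L\ge L_j$.

Let $\Phi$ be a $j$-face of size $L\ge L_j$, and set $L'=\lceil L^{\alpha/2d}\rceil\ge L_{j+1}$. The face $\Phi$ contains $c(L/L')^{d-j}$ $j$-faces of size $L'$ at mutual distance at least $5$. The probability that none of these is fillable is at most $\exp(-cL^{\alpha/2})$. By induction, all $(j+1)$-faces of size $L'$ inside $\Phi$ are fillable, except with probability $O(L^d)\exp(-(L')^\gamma)$. If both events succeed, then $\Phi$ can be built from a fillable $j$-face of size $L'$, since every added layer is a union of fillable $(j+1)$-faces.
\end{proof}

\begin{proof}[Proof of the first case of Theorem \ref{T:sharp}]
Percolation on the grid implies percolation on the torus. By monotonicity, and renaming $\eps$, one may assume that $\log_{(r-1)}n=(\lambda+2\eps)K$. Then $n-4\ge L_0$. By Lemma \ref{L:fill}, the box $[3,n-2]^d$ is fillable with high probability. This event involves only sites of $[n]^d$.

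Add the remaining $4d$ layers one at a time. In each of them, (S2) gives the $(r-1)$-neighbour bootstrap rule on a $(d-1)$-dimensional box. Assign to each site of the layer a tile in $[n]^d$ whose cube is firm and contains the site. By Lemma \ref{L:couple}, the sites satisfying (S1) dominate a product measure of density $cq$.

If $r=2$, one such site suffices, and it exists with high probability. If $r\ge3$, then $q\gg(\log_{(r-2)}n)^{-(d-r+1)}$. At such densities the $(r-1)$-neighbour process fills a $(d-1)$-dimensional cube of side $n-4$ with high probability \cite{CM,BBDM}, and the layer is a union of boundedly many such cubes.

So all sites are secure with high probability. If $s<r$, this is percolation. If $s=r$, apply the argument a second time with the parities exchanged.
\end{proof}

\section{Upper bound for probability of percolation}\label{S:ub}

\subsection{Spanned boxes}

Set $X=X_0\cap\Omega$, $\rho=2N+2$ and $\omega=\rho N$. A set is \emph{linked} if it is connected by steps of length at most $\rho$. A \emph{live set} is a tile or a linked set of $N+1$ sites, and so has diameter at most $\omega$. Write $A^*$ for the union of the live subsets of $A$.

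\begin{lemma}\label{L:dom}
Suppose that $X_0$ percolates on $\Z_n^d$, and extend it periodically to $\Z^d$. Then the $r$-neighbour bootstrap closure of $X^*$ contains $\Omega$.
\end{lemma}

\begin{proof}
The set $X^*$ is obtained from $X$ by deleting the linked components that have at most $N$ sites and are not tiles. The state of a site at time $N$ depends on at most one component, so $\R^N(X)=\R^N(X^*)$ by Lemma \ref{L:die}. Every $\R^t(X^*)$ lies in the closure of $X^*$, and $\R^t(X)\supseteq\Omega$ for large even $t$.
\end{proof}

A \emph{region} is a product $\Lambda$ of $d$ intervals of integers, each with at least two points, at most $r-2$ of which differ from $\Z$. The number that differ from $\Z$ is the \emph{type} of $\Lambda$. The coordinate hyperplanes through the endpoints of the intervals are its \emph{walls}. An \emph{orthant} is a region in which no interval is finite.

For a finite set $A\subseteq\Omega$, let $[A]_\Lambda$ be the smallest subset of $\Lambda$ that contains $A^*\cap\Lambda$ and contains every site of $\Lambda$ with at least $r$ neighbours in $[A]_\Lambda\cup\Lambda^c$. The \emph{hull} of $A$ is $A\cup[A]_\Lambda$. The set $A$ \emph{spans} if its hull is linked. A box is \emph{spanned} if it is the bounding box of a spanning subset of $X$.

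A site of $\Lambda$ has at most $r-2$ neighbours outside $\Lambda$. This has three consequences.
\begin{enumerate}[(i)]
\item The hull of $A$ lies in any union of boxes, at mutual distance greater than $2$, that contains $A$.
\item Each site of the hull is joined to $A$ by a path in the hull. So $A$ spans as soon as it lies in one linked component of its hull.
\item If a spanned box does not meet some wall, then it remains spanned when this wall is removed, by extending the interval to infinity on that side.
\end{enumerate}
For (iii), note that either the box misses $\Lambda$, or by (i) the wall is never used. In both cases the hull does not shrink.

\begin{lemma}\label{L:merge}
A spanning set with at least two sites is a disjoint union of two spanning sets whose bounding boxes are at distance at most $\rho$. If the hull of $A$ has a linked subset of diameter at least $m\ge\rho$, then $A$ has a spanning subset with diameter in $[m,3m]$.
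\end{lemma}

\begin{proof}
Partition $A$ into single sites, and repeatedly merge two parts whose hulls are within distance $\rho$. By (ii), all parts span. At the end, each live subset of $A$ lies in one part, and no site has neighbours in two of the hulls. So the hulls of the final parts are the linked components of the hull of $A$. The first claim follows by considering the last merger. For the second, take the first part of diameter at least $m$. Its diameter is at most $2m+\rho$.
\end{proof}

The \emph{clusters} of a finite set $Y$ are the boxes obtained by starting with the sites of $Y$ and repeatedly replacing two boxes within distance $\rho$ by the bounding box of their union. They are at mutual distance greater than $\rho$. By (i), they cover the hull of $Y$ in every region.

\begin{lemma}\label{L:cluster}
There is a constant $t_0=t_0(d,r,s)$ such that, for any box $Q$ of diameter $O(K)$, all clusters of $X\cap Q$ have diameter less than $t_0$ with probability $1-O(p)$.
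\end{lemma}

\begin{proof}
Take $t_0=\rho(Nd+1)$. If the claim fails, some box of diameter in $[t_0,3t_0]$ appears in the construction. It contains at least $t_0/\rho$ sites of $X$. The expected number of such boxes is $O(K^dp^{Nd+1})=O(p)$.
\end{proof}

Given a direction $i$ and an integer $k\geq2\rho$, a \emph{block} is a slab $\{u-\omega\le x_i\le u+k+\omega\}$. Its width is $k^+=k+2\omega+1$, and its \emph{interior} is $\{u\le x_i\le u+k\}$. The margins ensure that a live set meeting the interior lies in the block.

\begin{lemma}\label{L:slice}
Let $\Lambda$ be an orthant and let $Q$ be a box of side length at least $m$ in direction $i$. Suppose that $\Lambda$ has type at most $r-3$, or has a wall normal to direction $i$. Then there are at least $m/k^+-2$ disjoint blocks $S$ with the following property. If $Q$ is spanned in $\Lambda$, then the hull of $X\cap Q\cap S$ in $\Lambda_S$ has a linked subset of diameter at least $k-2\rho$. Here $\Lambda_S$ is $\Lambda$ with its $i$th interval replaced by $[u,u+k]$.
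\end{lemma}

\begin{proof}
Cut the range of $Q$ in direction $i$ into blocks, and discard the block, if any, that contains the wall normal to this direction. Each $\Lambda_S$ is a region. Let $A\subseteq X$ span, with bounding box $Q$. Declaring everything outside the interior of $S$ infected shows that, within this interior, the hull of $A$ in $\Lambda$ lies in the hull of $A\cap S$ in $\Lambda_S$. The former is linked and reaches both sides of $S$.
\end{proof}

The events for different blocks are independent. Taking $k=t_0+2\rho$ and applying Lemma \ref{L:cluster} gives the following.

\begin{corollary}\label{C:easy}
In the setting of Lemma \ref{L:slice}, if $m\ge K$ and $Q$ has diameter $O(K)$, then $Q$ is spanned with probability at most $p^{cK}$.
\end{corollary}

The remaining case is the one that determines the constant.

\begin{proposition}\label{P:main}
For every $\eps>0$ there is a $B\ge1$ such that, for small $p$, in any orthant of type $r-2$, a box $Q$ with diameter in $[BK,3BK]$ is spanned with probability at most $\exp(-(D\lambda-\eps)K)$.
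\end{proposition}

\subsection{Crossing blocks and growing rectangles}

Fix $0<\eps<1/4$. By Lemma \ref{L:convex} and monotone convergence, the maximum of $0$ and finitely many suitable tangents to $(1-2\eps)g$ is a function
\[
h(y)=\sum_ib_i\max\{\alpha_i-y,0\},\qquad b_i,\alpha_i>0,
\]
with $h\le(1-2\eps)g$ and $\int_0^\infty h(z^{D-1})\,dz\ge(1-3\eps)\lambda$. Choose $B\ge1$ with $B\ge D\alpha_i^{1/(D-1)}$ for all $i$. For $x'\le x$ in $[0,\infty)^D$, set
\[
U(x',x)=\sum_{j=1}^D(x_j-x_j')\,h\Big(\prod_{i\ne j}x_i'\Big).
\]

Choose coordinates so that the orthant is $\Lambda=\Z^D\times\{0,1,\dots\}^{r-2}$, and fix a box $Q$ of diameter at most $3BK$. The last $r-2$ coordinates are called \emph{vertical}. A \emph{rectangle} is a box $R\subseteq\Z^D$ inside the projection of $Q$. Let $\phi(R)$ be the sum of its side lengths, and let $x(R)$ be its vector of side lengths divided by $K$. Call $R$ \emph{spanned} if it is the bounding box of the projection of a spanning subset of $X\cap Q$.

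\begin{lemma}\label{L:grow}
There are constants $\delta,C>0$ with the following property. For rectangles $R'\subseteq R$ with $\phi(R)-\phi(R')\le\delta K$, there is an event $\mathcal D(R',R)$ that depends only on sites outside $R'\times\Z^{r-2}$, occurs whenever $R$ is spanned, and satisfies
\[
\prob(\mathcal D(R',R))\le C\exp\big(-K\,U(x(R'),x(R))\big).
\]
\end{lemma}

\begin{proof}
The constants $k$, $k'$ and $\delta$ will be chosen in this order. For each direction $j\le D$, cut the part of the range of $R$ outside the range of $R'$ into disjoint blocks, leaving at most $2k^+$ coordinates unused. Consider one block, say $\{-\omega\le x_1\le k+\omega\}$. Let $Y$ be the set of sites of $X\cap Q$ in this block that project into $R$.

\medskip\noindent\textbf{Bad blocks and open blocks.}
The \emph{cell} of a site $x$ is $(x_1,x_{D+1},\dots,x_d)\in\Z^{r-1}$. Cells are identified with the corresponding sets of sites. Write $f_0,\dots,f_{r-2}$ for the basis vectors of $\Z^{r-1}$. For $u\ge1$, the cell $uf_i$ is a \emph{gap} at the left end if no cube of a tile in $Y$ meets $uf_i$ or any of the cells $uf_i+f_{i'}$. Gaps at the right end are defined by the reflection $x_1\mapsto k-x_1$. The block is \emph{bad} if one of the following occurs.
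\begin{enumerate}[(B1)]
\item Some cluster of $Y$ has diameter at least $t_0$.
\item Some $N+1$ sites of $Y$, forming a set of diameter less than $t_0$, have all their vertical coordinates in $[-t_0,k'+1+t_0]$.
\item The cube of some tile in $Y$ contains a site with all vertical coordinates in $\{0,1\}$, and leaves the range of $R'$ in one of the coordinates $2,\dots,D$.
\item At one of the ends, for some $i\ge1$, none of the cells $f_i,2f_i,\dots,k'f_i$ is a gap.
\end{enumerate}
The event (B1) has probability $O(p)$ by Lemma \ref{L:cluster}, and (B2) has probability $O(K^{D-1}p^{N+1})=O(p)$. The event (B3) has probability at most $C\delta+o(1)$, with $C$ independent of $\delta$. By Harris's lemma, each cell in (B4) is a gap with probability at least $(1-q)^{O(K^{D-1})}\ge c$, where $c$ does not depend on $k'$. These events are independent for cells at least $4$ apart. So, given $k$, the probability that the block is bad can be made less than any prescribed constant by taking $k'$ large, then $\delta$ small, and then $p$ small.

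Let $\Phi_u$ be the part of the cell $uf_0$ within the range of $R'$ in the coordinates $2,\dots,D$. It is an $(r-1)$-face with vectors $e_1,e_{D+1},\dots,e_d$. Let $\Phi_u'$ be its reflection, and set $t_1=t_0+2\rho+1$. Call the block \emph{open} if, for some $u,u'\ge0$ with $u+u'=k-t_1$, each of $\Phi_1,\dots,\Phi_u,\Phi_1',\dots,\Phi'_{u'}$ is touched by an infected tile within that range. The two ends involve disjoint sets of sites. So with $y=\prod_{i\ne1}x_i(R')$, Lemma \ref{L:cross} gives
\begin{equation}\label{E:open}
\prob(\text{the block is open})\le(k+1)e^{-(k-t_1)g(y)}+o(1).
\end{equation}
Let $\mathcal D(R',R)$ be the event that every block is bad or open. It depends only on sites outside $R'\times\Z^{r-2}$.

\medskip\noindent\textbf{A spanned rectangle satisfies $\mathcal D(R',R)$.}
Let $A$ witness that $R$ is spanned, and suppose that the block is not bad. For $i\ge1$, choose a gap $u_if_i$ at the left end with $u_i\le k'$. Let $u_0$ be the least $u\in[1,k]$ for which $uf_0$ is a gap, with $u_0=k$ if there is none. Define $u_i'$ in the same way at the right end. It will be shown that
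\begin{equation}\label{E:gaps}
u_0+u_0'>k-t_0-2\rho.
\end{equation}
This suffices: by (B3), the faces $\Phi_u$ with $1\le u<u_0$ and $\Phi_u'$ with $1\le u<u_0'$ are touched by tiles within the range of $R'$, so the block is open.

One may assume that $u_0+u_0'<k$. Let $Z$ be the union of the clusters of $Y$ that contain more than $N$ sites of $Y$, or contain exactly a tile. Then $Z\supseteq Y^*$. By (B1) and (B2), any of these clusters that meets a cell with vertical coordinates in $[0,k'+1]$ is the cube of a tile. So $Z$ avoids each chosen gap $u_if_i$ and each cell $u_if_i+f_{i'}$, and likewise at the right end.

Let $V$ be the union of $\Lambda^c$, the set $\{x_1\notin[0,k]\}$, the \emph{left corner} formed by the cells in $\prod_i[0,u_i)$, and the right corner defined in the same way. The key claim is that a site $x\notin V\cup Z$ has at most $r-1$ neighbours in $V\cup Z$.

It has at most one neighbour in $Z$. Its neighbours in $V$ lie in other cells. Along each vertical axis, only the lower neighbour can lie in $V$. Along the first axis, $x-e_1\in V$ forces $x_1\le u_0$, while $x+e_1\in V$ forces $x_1\ge k-u_0'$, so at most one of these holds. Thus $x$ has at most $r-1$ neighbours in $V$, and the claim is clear unless it has exactly $r-1$.

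In that case one may assume by symmetry that $x-e_1\in V$. Let $\xi$ be the cell of $x$. Each cell $\xi-f_i$ either has a negative coordinate or lies in the left corner. Since $\xi$ is not in this corner, $\xi_i\ge u_i$ for some $i$. For $i'\ne i$, the cell $\xi-f_{i'}$ is then not in the corner, so $\xi_{i'}=0$. As $\xi-f_i$ must lie in the corner, $\xi=u_if_i$ is a chosen gap. So every neighbour of $x$ in $Z$ already lies in $V$, which proves the claim.

Since $A^*\subseteq V\cup Z$, the claim gives $[A]_\Lambda\subseteq V\cup Z$. In the slab $\{u_0\le x_1\le k-u_0'\}$, the hull of $A$ is therefore covered by the clusters of $Y$. The hull is linked and crosses this slab, so some cluster has diameter at least $k-u_0-u_0'-2\rho$. Now \eqref{E:gaps} follows from (B1).

\medskip\noindent\textbf{The probability of $\mathcal D(R',R)$.}
Set $\bar g=\min\{g,2h(0)\}$ and $\theta=e^{-2kh(0)}$. Then $h\le(1-2\eps)\bar g$, and $\bar g$ is bounded away from zero on the bounded range of possible values of $y$. So $k$ can be chosen such that, on this range,
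\begin{equation}\label{E:k}
2\big((k+3)e^{-(k-t_1)\bar g(y)}\big)^{1-\eps}\le e^{-k^+h(y)}.
\end{equation}
Then choose $k'$ and $\delta$ so that each block is bad with probability at most $\theta^{D/\eps}$.

For a block $S$, let $\zeta_S=1$ if $S$ is open and $\zeta_S=\theta$ otherwise. Let $n_j$ be the number of bad blocks in direction $j$. Then
\[
\mathbf 1_{\mathcal D(R',R)}\le\Big(\prod_S\zeta_S\Big)\prod_{j=1}^D\theta^{-n_j}.
\]
The variables $\zeta_S$ are all independent, because the sites that determine $\zeta_S$ leave the range of $R'$ only in the direction of $S$. Blocks in the same direction are bad independently. H\"older's inequality, with exponents $1/(1-\eps),D/\eps,\dots,D/\eps$, gives
\[
\prob(\mathcal D(R',R))\le\prod_S\big(\prob(S\text{ open})+\theta\big)^{1-\eps}\big(1+\theta^{-D/\eps}\,\prob(S\text{ bad})\big)^{\eps/D}.
\]
By \eqref{E:open} and \eqref{E:k}, each factor is at most $e^{-k^+h(y)}$, where $y$ is the value for the direction of $S$. The blocks cover all but $2k^+$ of the new coordinates in each direction, and the lemma follows.
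\end{proof}

\subsection{Hierarchies}

For $x\in[0,\infty)^D$, let $\Psi(x)$ be the infimum of $\sum_lU(x^{l-1},x^l)$ over all finite chains $0=x^0\le x^1\le\dots\le x^m=x$. Clearly $\Psi(x)\le\Psi(x')+U(x',x)$ for $x'\le x$.

\begin{lemma}\label{L:Psi}
\begin{enumerate}[(a)]
\item If $x,x'\le z\le x+x'+(\eta,\dots,\eta)$ with $\eta\geq0$, then $\Psi(z)\le\Psi(x)+\Psi(x')+D\eta h(0)$.
\item If $\sum_ix_i\ge B$, then $\Psi(x)\ge(1-3\eps)D\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a chain to $x$ and a chain $(x^l)$ to $x'$. Continue the first chain through the coordinatewise minima $\min\{x+x^l,z\}$. These points are at least $x^l$ and their increments are at most those of $(x^l)$. Since $h$ is non-increasing, they cost no more than the second chain. A last step to $z$ costs at most $D\eta h(0)$.

For (b), the cost of a chain is at least the integral of $\sum_jh(\prod_{i\ne j}x_i)\,dx_j$ along the polygonal path through it. Consider one term $\max\{\alpha-y,0\}$ of $h$, and stop the path at the point $\bar x$ where $\sum\bar x_i=D\alpha^{1/(D-1)}$. The form $\sum_j(\alpha-\prod_{i\ne j}x_i)\,dx_j$ is exact. By the inequality of arithmetic and geometric means, the integral for this term is at least
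\[
\alpha\sum_i\bar x_i-\prod_i\bar x_i\ge(D-1)\alpha^{D/(D-1)}=D\int_0^\infty\max\{\alpha-z^{D-1},0\}\,dz.
\]
Now sum over the terms of $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
It is shown by induction on $l$ that there are constants $C_l$ such that every rectangle $R$ with $\phi(R)\le l\delta K$ satisfies
\begin{equation}\label{E:hier}
\prob(R\text{ is spanned})\le K^{C_l}e^{-K\Psi(x(R))}.
\end{equation}
The case $l=0$ is vacuous. Let $A$ witness that $R$ is spanned. Split $A$ repeatedly by Lemma \ref{L:merge}, always keeping the part whose rectangle has the larger value of $\phi$. Let $A'$ be the last set in this sequence whose rectangle $R'$ has $\phi(R')\ge\phi(R)-\delta K$. The event $\mathcal D(R',R)$ occurs.

If $A'$ is a single site, then $K\Psi(x(R'))=O(1)$. By Lemma \ref{L:grow}, the probability of $\mathcal D(R',R)$ is $O(e^{-K\Psi(x(R))})$.

Otherwise, $A'$ splits into two parts, whose rectangles $R_1,R_2\subseteq R'$ have $\phi(R_i)\le(l-1)\delta K$. These rectangles are spanned disjointly, and this event is independent of $\mathcal D(R',R)$. By the van den Berg--Kesten inequality, induction and Lemma \ref{L:grow}, the probability of all three events is at most
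\[
CK^{2C_{l-1}}\exp\Big(-K\big(\Psi(x(R_1))+\Psi(x(R_2))+U(x(R'),x(R))\big)\Big).
\]
By Lemma \ref{L:Psi}(a) with $\eta=\rho/K$, this is $O(K^{2C_{l-1}}e^{-K\Psi(x(R))})$. There are $K^{O(1)}$ choices for $R'$, $R_1$ and $R_2$, so \eqref{E:hier} follows.

Now let $Q$ have diameter in $[BK,3BK]$. If its longest side is vertical, apply Corollary \ref{C:easy}. Otherwise its projection $R$ has $BK\le\phi(R)=O(K)$. By \eqref{E:hier} with $l$ bounded and Lemma \ref{L:Psi}(b), the box $Q$ is spanned with probability at most $K^{O(1)}e^{-(1-3\eps)D\lambda K}$. Since $\eps$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Removing the walls}

Fix $0<\eps<\lambda/2$, take $B$ from Proposition \ref{P:main}, and set
\[
m_{r-2}=BK,\qquad m_{r-3}=e^{(\lambda-\eps)K},\qquad m_j=\exp(m_{j+1}/m_{j+2}^2)\quad(-1\le j\le r-4).
\]
Then $\log_{(r-1)}m_{-1}=(\lambda-\eps+o(1))K$. Say that a box has \emph{scale $j$} if its diameter lies in $[m_j,3m_j]$.

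\begin{lemma}\label{L:scales}
Let $-1\le j\le r-3$. Let $\Lambda$ be a region of type at most $j+1$ in which every finite interval has more than $3m_{j+1}+1$ points. In any box of diameter at most $3m_j$, the expected number of spanned boxes of scale $j+1$ is $o(1)$, uniformly in $\Lambda$ and the box.
\end{lemma}

\begin{proof}
A box of scale $j+1$ meets at most one wall in each direction. By (iii), if it is spanned in $\Lambda$, then it is spanned in the orthant formed by the walls that it meets.

First let $j=r-3$. There are at most $m_{r-3}^DK^{O(1)}$ boxes of scale $r-2$ that meet $r-2$ walls, since their position is restricted in $r-2$ coordinates. By Proposition \ref{P:main}, they contribute at most $K^{O(1)}e^{-(D-1)\eps K}=o(1)$. The other boxes number $e^{O(K)}$, and by Corollary \ref{C:easy} each is spanned with probability at most $p^{cK}$.

Now let $j\le r-4$, and assume the lemma for $j+1$. Consider a box $Q$ of scale $j+1$ in an orthant of type at most $j+1$. Apply Lemma \ref{L:slice} along its longest side, with $k=\lceil4m_{j+2}\rceil$. If $Q$ is spanned, then by Lemma \ref{L:merge} each $Q\cap S$ contains a box of scale $j+2$ that is spanned in $\Lambda_S$. These events are independent, and by induction each has probability at most $1/2$. So $Q$ is spanned with probability at most $\exp(-cm_{j+1}/m_{j+2})$. The number of choices for $Q$ is $O(m_j^{2d})=\exp(o(m_{j+1}/m_{j+2}))$, and the result follows.
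\end{proof}

\begin{proof}[Proof of the second case of Theorem \ref{T:sharp}]
It suffices to treat the torus. By monotonicity, and renaming $\eps$, one may assume that $\log_{(r-1)}n=(\lambda-2\eps)K$. Then $3m_0<n\le m_{-1}$.

Suppose that $X_0$ percolates, and extend it periodically. By Lemma \ref{L:dom}, some finite subset of $X$ has a hull in $\Lambda=\Z^d$ that contains a linked set of diameter at least $m_0$. By Lemma \ref{L:merge}, some box of scale $0$ is spanned. Since $X$ has period $2n$ in each direction, this box can be taken inside $[3n]^d$. Within any one box of scale $0$, the sites are infected independently. So by Lemma \ref{L:scales} with $j=-1$, the expected number of such boxes is $o(1)$.
\end{proof}

This completes the proofs of Theorem \ref{T:sharp} and Corollary \ref{C:pc}. The exponents in Theorem \ref{T:univ} are not determined by the method. In two dimensions they are known for bootstrap rules of resistance $2$ \cite{BDMS}, and it would be interesting to find them for all attractive automata of that class.

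\end{document}
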